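\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Proof}{\noindent{\it Proof:}\ }
\newcommand{\QED}{\hfill\rule{1.5mm}{3mm}\medskip}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\Sm}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ov}{\overline}

\title{Classification of Simple Nuclear $C^*$-algebras\\
without the Universal Coefficient Theorem}
\author{Claude}
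\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stably finite separable simple nuclear $\Z$-stable \CA s, among them those of
tracial topological rank zero, are classified without the Universal Coefficient
Theorem. The invariant consists of $KK$-theory, traces, and a canonical lift to
$KK$-theory of the pairing between $K_0$ and traces. Stably projectionless
algebras are included. For arbitrary trace simplices, the ordinary pairing
suffices as soon as
$$KK(A,\R)\to{\rm Hom}(K_0(A),\mathbb R)$$
is injective, where $A$ is one of the two algebras and $\R$ is the hyperfinite
II$_1$ factor. Schafhauser's conjecture that it always suffices is shown to be
equivalent to a special case of this injectivity.
\end{abstract}

\section{Introduction}

By the theorem of Kirchberg and Phillips (\cite{K}, \cite{P}), two unital
separable simple nuclear purely infinite \CA s are isomorphic exactly when they
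are $KK$-equivalent in a unit preserving way. The Universal Coefficient Theorem
(UCT) enters only afterwards, to produce the $KK$-equivalence from $K$-theory.
On the stably finite side the UCT has been part of the proofs themselves.
Lin (\cite{Ln}) showed that unital separable simple nuclear \CA s of tracial
topological rank zero which satisfy the UCT are determined by their scaled
ordered $K_0$-groups and their $K_1$-groups. With traces added to the
invariant, his theorem has been extended to all unital separable simple nuclear
$\Z$-stable \CA s satisfying the UCT (\cite{GLN}, \cite{EGLN}, \cite{TWW},
\cite{CETWW}; see \cite{CGSTW} for a second proof), and by Gong and Lin to the
stably projectionless ones (\cite{GL}). Here $\Z$ is the Jiang--Su algebra.

Schafhauser (\cite{Sc2}) proved without the UCT that two unital separable
simple nuclear $\Z$-stable \CA s $A$ and $B$ are isomorphic if some unital
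embedding $A\to B$ is invertible in $KK$-theory and on traces. He conjectured
(Conjecture D in \cite{Sc2}) that the embedding is not needed: $A\cong B$
should follow from a unit preserving $KK$-equivalence $\kappa\in KK(A,B)$ and an
affine homeomorphism $\gamma:T(B)\to T(A)$ of the tracial state spaces with
\begin{equation}\label{pair}
\tau(\kappa(g))=\gamma(\tau)(g)\qquad(\tau\in T(B),\ g\in K_0(A)).
\end{equation}
He also asked for any modification of (\ref{pair}) which makes the conjecture
true.

In this paper we give such a modification and determine when it agrees with
(\ref{pair}). Let $\iota:B\to\ov B$ be the inclusion into the uniform tracial
completion, an algebra which depends only on $T(B)$. The map $\gamma$ is induced
by a homomorphism $A\to\ov B$. This homomorphism is unique only up to approximate
unitary equivalence in the trace norm. We show that its class
$[\gamma]\in KK(A,\ov B)$ is nevertheless determined by $\gamma$ (\ref{Tclass}).
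Our main theorem (\ref{Tmain}) says that $A\cong B$ if and only if there are
$\kappa$ and $\gamma$ as above with
\begin{equation}\label{comp}
\iota_*\kappa=[\gamma]\quad\mbox{in }KK(A,\ov B).
\end{equation}
The theorem also covers non-unital algebras. Together with the theorem of
Kirchberg and Phillips it classifies all separable simple nuclear $\Z$-stable
\CA s up to stable isomorphism.

The second half of \ref{Tmain} says that (\ref{pair}) is enough, whatever the
trace simplex, if the map $KK(A,\R)\to{\rm Hom}(K_0(A),\mathbb R)$ is injective.
So only half of the UCT is needed, for one of the two algebras and for a single
coefficient algebra. This proves Schafhauser's conjecture whenever $A$ is
$KK$-equivalent to $C\otimes\mathcal D$, with $C$ in the UCT class and
$\mathcal D$ any finite strongly self-absorbing algebra (\ref{Cssa}). The case
where $A$ and $B$ are both strongly self-absorbing is Theorem C of \cite{Sc2}.

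We do not decide the conjecture in general. We prove (\ref{Tequiv}) that it is
equivalent to its special case for algebras with two extremal traces. It is also
equivalent to the following statement: two faithful tracial states on a unital
separable nuclear \CA\ $C$ which agree on $K_0(C)$ have the same class in
$KK(C,\R)$. Thus (\ref{comp}) cannot be replaced by (\ref{pair}) without proving
this case of the UCT, which is a relative of the $\R^\omega$-UCT problem of
\cite{STW}.

The work closest to ours, besides \cite{Sc2}, is the recent preprint \cite{X} on
group actions. It is observed there that, for unital algebras, the
classification argument goes through without the UCT once an identity of the
type (\ref{comp}) holds for one choice of the tracial map; the UCT is used to
determine the class of that map. The unital case of the sufficiency of
(\ref{comp}) should be regarded as anticipated by that observation. To our
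knowledge, the independence of the choice, the non-unital case, the reduction to
$\R$ and the converse in \ref{Tequiv} are new. Classes of traces in $KK$-theory
with coefficients in II$_1$ factors were introduced, as a limit over all such
factors, in \cite{AAS}; see also \cite{HW} for maps into a fixed factor under
the UCT.

Section 2 constructs infinite sums in $KK(D,\ov B)$ and defines $[\gamma]$ by
an Eilenberg swindle. Section 3 proves the existence theorem by the
trace-kernel method of \cite{Sc1} and \cite{CGSTW}. Section 4 constructs simple
algebras with prescribed $KK$-class and traces. Section 5 combines these with a
Baire category argument to pass from $\R$ to $\ov B$. The classification results
are in Section 6.

\section{A Summation Construction}

\begin{NN}\label{NKK}
{\rm We write $D^+$ for $D$ with a new unit adjoined, even if $D$ is unital, and
$\theta^+$ for the unital extension of a homomorphism $\theta$. For separable
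$D$ and arbitrary $E$, the group $KK(D,E)$ is the inductive limit of
$KK(D,E_0)$ over the separable subalgebras $E_0\subset E$ (Appendix B of
\cite{CGSTW}). Kasparov products are written as compositions. Inclusions of full
corners induce isomorphisms, which we usually suppress. If $D$ is nuclear, every
extension gives a six-term exact sequence for $KK(D,\cdot)$ (\cite{Sk}). We use
Cuntz's description of $KK(D,E)$ as the homotopy classes of homomorphisms
$qD\to E\otimes\K$ (\cite{Cu}).

Two homomorphisms $\phi,\psi:D\to E$ which agree modulo an ideal $I$ form a
{\it Cuntz pair} and have a class $[\phi,\psi]\in KK(D,I)$. This class is
natural, homotopy invariant and additive over orthogonal sums. Its image in
$KK(D,E)$ is $[\phi]-[\psi]$, and $[\phi,\psi]+[\psi,\chi]=[\phi,\chi]$.
Moreover $[\Ad u\circ\phi,\phi]=0$ if $u$ is a unitary in $I^+$, or if
$u=e^{ih}$ for a self-adjoint $h\in E$ which commutes with $\phi(D)$ modulo $I$.
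A Cuntz pair defined on a possibly non-separable algebra $P$ induces a map
$[\phi,\psi]_*:KK(D,P)\to KK(D,I)$. See Section 5 of \cite{CGSTW}.}
\end{NN}

\begin{NN}\label{NC}
{\rm Let $\C$ be the class of separable simple nuclear $\Z$-stable \CA s $B$
such that $T(B)$ is non-empty and compact and every densely defined lower
semicontinuous trace is bounded. It contains all the finite unital ones, and it
is closed under passing to matrix algebras. A separable simple nuclear
$\Z$-stable \CA\ is either purely infinite or stably isomorphic to a member of
$\C$ (Section 2 of \cite{CE}). Algebras in $\C$ have stable rank one (\cite{Ro},
\cite{FLL}). They also have strict comparison (\cite{Ro}): if
$a,b\in(B\otimes\K)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$, where
$d_\tau(a)=\lim_n(\tau\otimes\Tr)(a^{1/n})$, then $a$ is a limit of elements
$w^*bw$.

For $B\in\C$ put $\|b\|_2=\sup_{\tau\in T(B)}\tau(b^*b)^{1/2}$ and
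$B_\infty=\ell^\infty(B)/c_0(B)$. Let $J_B\subset P_B\subset B_\infty$ consist
of the classes of the $\|\cdot\|_2$-null and the $\|\cdot\|_2$-Cauchy sequences
respectively. Set
$$B^\infty=B_\infty/J_B\qquad\mbox{and}\qquad\ov B=P_B/J_B\subset B^\infty.$$
Let $q:B_\infty\to B^\infty$ be the quotient map, let $j:B\to P_B$ be the
embedding by constant sequences, and let $\iota=qj$. The algebra $\ov B$ is
unital, each $\tau\in T(B)$ extends to it, and its unit ball is the
$\|\cdot\|_2$-completion of that of $B$. So elements of $B^\infty$ may also be
represented by bounded sequences in $\ov B$. If $B$ has a unique tracial state,
then $\ov B\cong\R$.

A map $r:\mathbb N\to\mathbb N$ with $r(n)\to\infty$ gives endomorphisms $r^*$
of $B_\infty$ and $B^\infty$ by $(b_n)\mapsto(b_{r(n)})$. Note that $r^*j=j$ and
that $r^*x-x\in J_B$ for $x\in P_B$.}
\end{NN}

We need the following known results. They apply because $\ov B$ is a factorial
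tracially complete \CA\ with property $\Gamma$.

\begin{thm}\label{Tknown}
Let $B\in\C$ and let $D$ be separable and nuclear.

{\rm (1) (Theorem A in \cite{ET}; Section 7 of \cite{TC})} $\ov B$ has real rank
zero. If $p,p'\in\ov B$ are projections with $\tau(p)\le\tau(p')$ for all
$\tau\in T(B)$, then $p$ is equivalent to a subprojection of $p'$.

{\rm (2) (Theorem D in \cite{TC})} For every continuous affine map
$\gamma:T(B)\to T(D^+)$ there is a homomorphism $\theta_\gamma:D\to\ov B$ with
$\tau\circ\theta_\gamma^+=\gamma(\tau)$ for all $\tau$.

{\rm (3) (Theorem A in \cite{CETW}; see also \cite{TC})} Let
$\theta_n,\theta:D\to\ov B$ be homomorphisms such that
$\tau(\theta_n(d))\to\tau(\theta(d))$ uniformly on $T(B)$ for each $d\in D$.
Then $(\theta_n)_n$ and $\theta$ are unitarily equivalent as maps into
$B^\infty$.
\end{thm}

The next lemma is a weak form of Proposition 2.1 in \cite{CETW}. We include a
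short proof.

\begin{Lem}\label{Lexp}
Let $B\in\C$, let $N\subset B^\infty$ be a separable $C^*$-subalgebra and let
$w\in B^\infty\cap N'$ be a unitary. Then $w=e^{ih}e^{ik}$ for self-adjoint
$h,k\in B^\infty\cap N'$ of norm at most $\pi$.
\end{Lem}

\Proof
Write $B\cong B\otimes\Z\otimes\Z\otimes\cdots$. The completions of the far
tensor factors are unital copies of $\R$ in $\ov B$ which are asymptotically
central for $\|\cdot\|_2$. So for each $n$ there is a unital copy of $M_n$ in
$B^\infty$, with matrix units $e_{lm}$, which commutes with $N$ and $w$. Let
$s=e^{ia}\in M_n$ be the cyclic shift, where $a=a^*\in M_n$ and $\|a\|\le\pi$.
Let $d=\sum_{l=1}^nw^le_{ll}$. Then
$$e^{idad^*}e^{-ia}=dsd^*s^*=w(1-e_{11})+w^{1-n}e_{11}.$$
This is within $2n^{-1/2}$ of $w$ for the norm $\limsup\|\cdot\|_2$. Let
$n\to\infty$ and use a diagonal sequence.
\QED

In particular, unitaries in $B^\infty$ lift to sequences of unitaries in $\ov B$.
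Let $\Sm\subset\ell^\infty(\ov B)$ be the norm closure of the ideal of sequences
with $\sum_n\|x_n\|_2^2<\infty$. Let $s:\Sm\to\Sm$ be the shift
$(x_n)\mapsto(x_{n+1})$.

\begin{Lem}\label{Lsum}
Let $B\in\C$. For separable $D$ there is a homomorphism
$\Sigma:KK(D,\Sm)\to KK(D,\ov B)$, natural for Kasparov products in the first
variable, such that $\Sigma=(\ev_1)_*+\Sigma\circ s_*$. If
$\theta_n,\theta:D\to\ov B$ are homomorphisms with
$(\theta_n(d)-\theta(d))_n\in\Sm$ for all $d\in D$, then
\begin{equation}\label{tele}
\Sigma[(\theta_{n+1})_n,(\theta_n)_n]=[\theta]-[\theta_1].
\end{equation}
\end{Lem}

\Proof
Put $M=\ov B$. Consider the sequences $\xi=(\xi_n)$ in $M$ for which the partial
sums of $\sum\xi_n^*\xi_n$ are bounded and $\|\cdot\|_2$-Cauchy. For finite sums
we have
$|\sum\xi_n^*\eta_n|^2\le\|\sum\xi_n^*\xi_n\|\sum\eta_n^*\eta_n$. Hence
$\langle\xi,\eta\rangle=\sum\xi_n^*\eta_n$ converges in $\|\cdot\|_2$ and is an
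$M$-valued inner product. Let $\E$ be the Hilbert $M$-module obtained by
completion. (For $M=\R$, the algebra $\K(\E)$ of compact operators is Breuer's
ideal.) The algebra $\ell^\infty(M)$ acts on $\E$ by diagonal operators
$\Delta(x)$, and the unilateral shift $V$ is an adjointable isometry. The action
$c:M\to\K(\E)$ on the first coordinate identifies $M$ with a full corner.

We claim that $\Delta(\Sm)\subset\K(\E)$. Let $x\in\ell^\infty(M)$ with
$\sum\|x_n\|_2^2<\infty$, and let $\ep>0$. By real rank zero there are
projections $p_n$ in the hereditary subalgebras generated by $(|x_n|-\ep)_+$
with $\|x_n-x_np_n\|\le2\ep$. Then $\tau(p_n)\le t_n:=\ep^{-2}\|x_n\|_2^2$ for
all $\tau$. Finitely supported sequences act compactly, so we may assume that
$\sum t_n\le1$. Choose orthogonal projections $r_n$ of trace $t_n$ in a unital
copy of $\R$ in $M$. By \ref{Tknown}(1) there are $v_n$ with $v_n^*v_n=p_n$ and
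$v_nv_n^*\le r_n$. Then $\xi=(v_n^*)\in\E$, and
$\xi\langle\xi,\eta\rangle=(p_n\eta_n)_n$. So $\Delta((p_n))$ is compact, and
$\Delta(x)$ is within $2\ep$ of $\K(\E)$. This proves the claim.

Put $\Sigma=c_*^{-1}\Delta_*$. The first formula follows from the orthogonal
decomposition $\Delta(x)=c(x_1)+V\Delta(sx)V^*$. For (\ref{tele}), let
$y=[(\theta_n)_n,(\theta)_n]$. The class to be summed is $s_*y-y$, and
$\Sigma(s_*y-y)=-(\ev_1)_*y=[\theta]-[\theta_1]$.
\QED

\begin{thm}\label{Tclass}
Let $B\in\C$, let $D$ be any separable \CA\ and let $\phi,\psi:D\to\ov B$ be
homomorphisms. Suppose that there are unitaries $u_n\in\ov B$ with
$\|u_n\phi(d)u_n^*-\psi(d)\|_2\to0$ for all $d\in D$. Then $[\phi]=[\psi]$ in
$KK(D,\ov B)$.
\end{thm}

\Proof
Let $(d_l)$ be dense in $D$. For each $n$, the following holds for all
sufficiently large $m$ and $m'$: there are self-adjoint $h,k\in\ov B$ of norm at
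most $\pi$ such that
\begin{equation}\label{hk}
\|u_{m'}u_m^*-e^{ih}e^{ik}\|_2,\quad\|[h,\psi(d_l)]\|_2,\quad
\|[k,\psi(d_l)]\|_2\ <\ 2^{-n}\qquad(l\le n).
\end{equation}
Indeed, a sequence of counterexamples with $m,m'\to\infty$ would give a unitary
in $B^\infty\cap\psi(D)'$ which violates \ref{Lexp}.

Put $\theta_n=\Ad u_n\circ\phi$. After passing to a subsequence, (\ref{hk})
holds for $m=n$, $m'=n+1$ and some $h_n,k_n$, and
$\|\theta_n(d_l)-\psi(d_l)\|_2<2^{-n}$ for $l\le n$. Then $\Theta=(\theta_n)_n$
agrees with $(\psi)_n$ modulo $\Sm$. The elements $H=(h_n)$ and $H'=(k_n)$
commute with $\Theta(D)$ modulo $\Sm$. Also $W=(u_{n+1}u_n^*)_n$ equals
$W_0e^{iH}e^{iH'}$ for a unitary $W_0\in1+\Sm$. By \ref{NKK},
$$[(\theta_{n+1})_n,(\theta_n)_n]=[\Ad W\circ\Theta,\Theta]=0.$$
Now (\ref{tele}) gives $[\psi]=[\theta_1]=[\phi]$.
\QED

\begin{Def}\label{Dgamma}
{\rm Let $D$ be separable and nuclear, let $B\in\C$, and let
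$\gamma:T(B)\to T(D^+)$ be continuous and affine. We put
$$[\gamma]=[\theta_\gamma]\in KK(D,\ov B).$$
By \ref{Tknown}(3) and \ref{Tclass}, this does not depend on the choice of
$\theta_\gamma$. We regard $T(D)$ as a subset of $T(D^+)$. Taking $B=\Z$, each
tracial state $\sigma$ on $D$ has a class $[\sigma]\in KK(D,\R)$. We call
$\gamma$ {\it faithful} if each $\gamma(\tau)$ is faithful on $D^+$.

If $\gamma$ is induced by a homomorphism $\phi:D\to B$, then
$\iota_*[\phi]=[\gamma]$. The next section proves a converse.}
\end{Def}

\section{An Existence Theorem}

Call a homomorphism $\theta:D\to B^\infty$ {\it admissible} if it is unitarily
equivalent to $\theta_\gamma$ for a faithful $\gamma$. A {\it lift} of $\theta$
is a homomorphism $\psi:D\to B_\infty$ with $q\psi=\theta$. For unital $B$ the
following lemma is essentially in Section 7 of \cite{CGSTW}, and its method is
that of \cite{Sc1}. We give a proof which covers all of $\C$. Pure largeness is
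checked through Cuntz comparison, as in \cite{BG}.

\begin{Lem}\label{Llift}
Let $D$ be separable and nuclear, let $B\in\C$ and let $\theta:D\to B^\infty$ be
admissible.

{\rm (1)} If $[\theta]\in q_*KK(D,B_\infty)$, then $\theta$ has a lift.

{\rm (2)} If $\psi$ is a lift and $\lambda\in KK(D,J_B)$, then there is a lift
$\phi$ with $[\phi,\psi]=\lambda$.

{\rm (3)} Two lifts with $[\phi,\psi]=0$ are unitarily equivalent in
$(B^+)_\infty$.
\end{Lem}

\Proof
Put $J=J_B$ and $E=q^{-1}(\theta(D))$, so that $E^+/J\cong D^+$. We first prove:

\smallskip
$(*)$ if $x\in E^+$ is positive and $x\notin J$, then each $y\in J_+$ is a limit
of elements $z^*xz$ with $z\in J$.
\smallskip

We may represent $x$ and $y$ by positive contractions $x_n\in B^+$ and
$y_n\in B$. Since $\theta$ is admissible and $T(B)$ is compact, there is $c>0$
with $\tau(x_n)\ge3c$ for all $\tau$ and all large $n$. By Dini's theorem there
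is a positive contraction $e\in B$ with $\tau(e)\ge1-c$ for all $\tau$. Then
$\tau(e^{1/2}(x_n-c)_+e^{1/2})\ge c$. On the other hand, for $\ep>0$ we have
$d_\tau((y_n-\ep)_+)\le\tau(y_n)/\ep\to0$ uniformly. Strict comparison gives
$w_n\in B$ with
$$\|w_n^*(x_n-c)_+w_n-(y_n-\ep)_+\|\to0.$$
Put $z_n=g(x_n)w_n$, where $g(t)=((t-c)_+/t)^{1/2}$. Then
$cz_n^*z_n\le z_n^*x_nz_n=w_n^*(x_n-c)_+w_n$. So $(z_n)$ defines $z\in J$ with
$z^*xz=(y-\ep)_+$. This proves $(*)$.

Each separable subset of $E$ lies in a separable subalgebra $E_0$ with
$q(E_0)=\theta(D)$ such that $(*)$ holds for $E_0$ and $J_0=E_0\cap J$. To see
this, build an increasing sequence of separable subalgebras. At each stage add
the elements $z$ required for a countable dense set of $y$'s and for all
$(x-\delta)_+\notin J$, with $x$ in a countable dense set of positive elements
and $\delta$ rational. For the closure of the union, use that
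$\|x-x'\|<\delta$ implies $(x-\delta)_+=d^*x'd$ for some $d$.

Let $x\in E_0^+\setminus J_0$ be positive and put $H=\ov{xJ_0x}$. By $(*)$, $H$
is full in $J_0$. Let $a,f\in H$ be positive contractions with $fa=a$. Apply
$(*)$ to $x'=(1-f)x(1-f)$ and $a$, and put $v=(x')^{1/2}zf\in H$. Then $v^*v$ is
as close to $a$ as we wish, and $avv^*=0$. By the criterion of Hjelmborg and
R\o rdam (\cite{HR}), $H$ is stable. The case $x=1$ shows that $J_0$ is stable.
Thus the unitization of
\begin{equation}\label{ext}
0\to J_0\to E_0\to D\to0
\end{equation}
is purely large. By the theorem of Elliott and Kucerovsky (\cite{EK}; see
\cite{Ga1} for the passage to the non-unital extension), (\ref{ext}) is
absorbing. Hence each splitting $D\to E_0\subset M(J_0)$ is an absorbing
representation (\cite{Th}; Section 5 of \cite{CGSTW}).

(1) The class of (\ref{ext}) maps to the boundary of $[\theta]$ in $KK^1(D,J)$,
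which is zero. So it vanishes in $KK^1(D,J_0)$ when $E_0$ is large enough. An
absorbing extension with trivial class splits.

(2) Take $E_0\supset\psi(D)$ so large that $\lambda$ comes from $KK(D,J_0)$.
Since $\psi$ is absorbing, each element of $KK(D,J_0)$ has the form
$[\phi,\psi]$ with $\phi:D\to M(J_0)$ (\cite{Th}; Section 5 of \cite{CGSTW}).
Such a $\phi$ has range in $E_0$.

(3) Take $E_0$ so large that $[\phi,\psi]=0$ in $KK(D,J_0)$. Theorem A of
\cite{Sz} says that two absorbing representations which form a Cuntz pair of
trivial class are asymptotically unitarily equivalent by unitaries in $1+J_0$.
A diagonal sequence gives a single unitary in $(B^+)_\infty$.
\QED

\begin{NN}\label{Nphantom}
{\rm Let $A$ and $B$ be separable. Call $x\in KK(A,B)$ a {\it phantom} if there
is $\tilde x\in KK(A,c_0(B))$ with $(\ev_n)_*\tilde x=x$ for all $n$. Phantoms
form a two-sided ideal for the Kasparov product, and they vanish on $K$-theory.
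If $A$ is nuclear and $j_*x=0$ in $KK(A,B_\infty)$, then $x$ is a phantom, by
the exact sequence of $c_0(B)\subset\ell^\infty(B)$. In particular, the classes
of approximately unitarily equivalent maps on $A$ then differ by a phantom. The
next lemma is the analogue of a familiar fact in homotopy theory.}
\end{NN}

\begin{Lem}\label{Lphantom}
The product of two phantoms is zero. Hence the sum of a $KK$-equivalence and a
phantom is a $KK$-equivalence.
\end{Lem}

\Proof
Let $x\in KK(A,B)$ and $y\in KK(B,C)$ be phantoms. We may assume that $B$ and
$C$ are stable. Let $s$ be the shift on $c_0(B)$ and put
$d=\tilde x-s_*\tilde x$. All coordinates of $d$ vanish, and the diagonal
inclusion $c_0(B)\to B\otimes\K$ carries $d$ to $x$. So it suffices to show that
$(y\otimes\id_{c_0})\circ d=0$.

Represent $d$ by a homomorphism $(\delta_n):qA\to c_0(B)$. Choose homotopies
$\delta_n^t$, $t\in[0,1]$, from $0$ to $\delta_n$. Represent $\tilde y$ by a
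Cuntz pair. Its coordinates $\alpha_m,\beta_m:B\to M(C)$ satisfy
$[\alpha_m,\beta_m]=y$ and $\|\alpha_m(b)-\beta_m(b)\|\to0$. By compactness and
separability, if $m(n)$ grows fast enough, then
$$\sup_t\|(\alpha_{m(n)}-\beta_{m(n)})(\delta_n^t(a))\|\to0
\qquad(a\in qA).$$
The pair $(\bigoplus_n\alpha_{m(n)},\bigoplus_n\beta_{m(n)})$ on $c_0(B)$
represents $y\otimes\id_{c_0}$, because $KK$ turns countable direct sums in the
first variable into products (19.7.1 in \cite{Bl2}). Its composition with
$(\delta_n)$ is homotopic to zero through the Cuntz pairs
$((\alpha_{m(n)}\delta_n^t)_n,(\beta_{m(n)}\delta_n^t)_n)$.
\QED

We will use Theorem 4.3 of \cite{Ga2}: if $D$ is separable, $E$ is unital and
$\psi:D\to E_\infty$ is unitarily equivalent to $r^*\psi$ for every $r$, then
$\psi$ is unitarily equivalent to a homomorphism $D\to E$. If $E=B^+$ and
$\psi(D)\subset B_\infty$, this homomorphism has range in $B$.

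\begin{thm}\label{Texist}
Let $D$ be separable and nuclear and let $B\in\C$. Let $\gamma:T(B)\to T(D^+)$
be faithful, and let $\kappa\in KK(D,B)$ satisfy $\iota_*\kappa=[\gamma]$. Then
there is a homomorphism $\phi:D\to B$ which induces $\gamma$ and for which
$[\phi]-\kappa$ is a phantom.
\end{thm}

\Proof
By \ref{Llift}(1), $\theta_\gamma$ has a lift $\psi_0$. All lifts of
$\theta_\gamma$ have range in $P_B$. The class $j_*\kappa-[\psi_0]\in KK(D,P_B)$
vanishes in $KK(D,\ov B)$, so it comes from some $\lambda\in KK(D,J_B)$. Choose a
lift $\psi$ with $[\psi,\psi_0]=\lambda$. Then $[\psi]=j_*\kappa$ in
$KK(D,P_B)$.

For each $r$, the maps $r^*$ and $\id$ form a Cuntz pair on $P_B$ with respect
to $J_B$. This is the reason for working in $P_B$ and not in $B_\infty$. We get
$$[r^*\psi,\psi]=[r^*,\id]_*[\psi]=[r^*,\id]_*j_*\kappa=[j,j]\circ\kappa=0.$$
By \ref{Llift}(3), $\psi$ is unitarily equivalent to every $r^*\psi$. So it is
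unitarily equivalent to $j\phi$ for some $\phi:D\to B$. Then $\phi$ induces
$\gamma$, and $j_*([\phi]-\kappa)=0$ in $KK(D,B_\infty)$.
\QED

\section{A Construction of Simple Algebras}

Kumjian (\cite{Ku}) used Toeplitz--Pimsner algebras to embed a unital separable
nuclear \CA\ in a $KK$-equivalent purely infinite simple one. We obtain a stably
finite version by using a module which has finite trace but on which no non-zero
element acts compactly.

\begin{thm}\label{Trange}
Let $\tau_1,\dots,\tau_k$ be faithful tracial states, not necessarily distinct,
on a unital separable nuclear \CA\ $C_0$. Then there are a unital $A\in\C$ with
exactly $k$ extremal tracial states and a unital embedding $C_0\to A$ which is a
$KK$-equivalence, such that these states restrict to $\tau_1,\dots,\tau_k$.
\end{thm}

\Proof
Step (I): (The module)

By \cite{JS} there is a unital $Y\in\C$ with exactly $k$ extremal tracial states
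$\sigma_1,\dots,\sigma_k$ for which $\mathbb C\to Y$ is a $KK$-equivalence. Put
$C=\Z\otimes C_0\otimes Y$. Let $\nu:T(Y)\to T(C)$ be the affine map with
$\nu(\sigma_i)=\tr\otimes\tau_i\otimes\sigma_i$. Its values are faithful, and
$\nu(\sigma)|_Y=\sigma$. The cone $C_0(0,1]\otimes C$ is contractible. So
\ref{Texist} gives an injective homomorphism $\phi$ from the cone to $M_2(Y)$
with
$$(\sigma\otimes\Tr)\circ\phi={\rm Lebesgue}\otimes\nu(\sigma)
\qquad(\sigma\in T(Y)).$$
Let $H\subset Y^2$ be the essential submodule of $\phi$. The algebra $C$ acts
unitally on $H$ through the multipliers of the cone. Let
$\E=(\Z\otimes C_0)\otimes H$ be the exterior tensor product. It is a Hilbert
$C$-module, and $C$ acts on the left through the factor $H$.

The elements $e_n=\phi(t^{1/n}\otimes1)$ form an approximate unit of $\K(\E)$.
For $c\ne0$ the sequence $ce_n=\phi(t^{1/n}\otimes c)$ is not Cauchy. So the left
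action is injective and meets $\K(\E)$ only in $0$. For $\tau\in T(C)$ let
$\Tr_\tau$ be the induced trace on the adjointable operators on $\E$ (Section 1
of \cite{LN}). It takes the value $\tau(\langle\eta,\xi\rangle)$ at the operator
$\xi\langle\eta,\cdot\rangle$. Hence
\begin{equation}\label{ind}
\Tr_\tau(c)=\lim_n\Tr_\tau(ce_n)=\nu(\tau|_Y)(c)\qquad(c\in C).
\end{equation}

Step (II): (The algebra)

Let $\mathcal T$ be the Toeplitz--Pimsner algebra of $\E$. It is the closed span
of the products $T_\xi T_\eta^*$ of creation and annihilation operators, with
$\xi\in\E^{\otimes m}$, $\eta\in\E^{\otimes n}$ and $m,n\ge0$. It is nuclear
(4.6.25 in \cite{BO}), and $C\to\mathcal T$ is a $KK$-equivalence (\cite{Pi}).
Since no non-zero element acts compactly, $\mathcal T$ is also the
Cuntz--Pimsner algebra of $\E$.

By Theorem 3.9 of \cite{Sw}, $\mathcal T$ is simple provided that $\E$ is full,
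no non-trivial ideal $I$ of $C$ satisfies $\langle\E,I\E\rangle\subset I$, and no
$\E^{\otimes n}$ with $n\ge1$ is isomorphic to $C$. If $I\ne0$, then
$\langle H,IH\rangle$ contains a non-zero element of the simple unital algebra
$Y$. This gives the first two conditions. If the third failed, the identity of
$\E^{\otimes n}$ would be compact. Then $e_l\otimes1\to1$ in norm, and so
$e_l\to1$, which is false.

Step (III): (The traces)

We show that restriction is a bijection from $T(\mathcal T)$ onto $\nu(T(Y))$.
Let $\omega\in T(\mathcal T)$ and $\tau=\omega|_C$. On
$\K(\E)\subset\mathcal T$, the trace $\omega$ agrees with $\Tr_\tau$. So
$\omega(e_n)\to1$, and (\ref{ind}) gives
$\tau(c)=\lim\omega(ce_n)=\nu(\tau|_Y)(c)$. Thus $\tau\in\nu(T(Y))$.

Since $\omega(T_\xi T_\eta^*)=\omega(T_\eta^*T_\xi)$, the trace $\omega$ is
determined by $\tau$ once we know that $\omega(T_\zeta)=0$ for
$\zeta\in\E^{\otimes n}$, $n\ge1$. We have $\E^{\otimes n}=\Z\otimes H_n$ with
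$H_n=\E^{\otimes(n-1)}\otimes_C(C_0\otimes H)$. Here $\Z$ acts on the right
through the first factor and on the left through the second. We may take
$\zeta=z\otimes\eta$. Choose a unitary $u\in\Z$ with $\tr(u^m)=0$ for $m\ne0$
(\cite{Ro}). By Bessel's inequality,
$$|\tau(\langle\zeta,u^m\zeta u^{-m}\rangle)|\le
|\tr(z^*zu^{-m})|\,\|\eta\|^2\to0.$$
So the averages $\zeta_l=l^{-1}\sum_{m=1}^lu^m\zeta u^{-m}$ satisfy
$\tau(\langle\zeta_l,\zeta_l\rangle)\to0$. But
$|\omega(T_\zeta)|^2=|\omega(T_{\zeta_l})|^2\le
\tau(\langle\zeta_l,\zeta_l\rangle)$. Hence $\omega(T_\zeta)=0$.

Conversely, let $\tau\in\nu(T(Y))$. By (\ref{ind}), $\Tr_\tau|_C=\tau$. By
induction in stages (Section 1 of \cite{LN}), the trace induced by $\tau$ on the
operators on $\E^{\otimes N}$ is a state which restricts to $\tau$ on $C$.
Compose it with the compression from the Fock module to $\E^{\otimes N}$. For
large $N$, the resulting state on $\mathcal T$ takes at $T_\xi T_\eta^*$ the
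value $\tau(\langle\eta,\xi\rangle)$ if $\xi$ and $\eta$ have the same degree,
and $0$ otherwise. So these states converge to a state $\omega$ which extends
$\tau$. The formula shows that $\omega(xT_\xi T_\eta^*)=\omega(T_\xi T_\eta^*x)$
for $x\in C$ and for $x=T_\zeta$, $\zeta\in\E$. Hence $\omega$ is a trace.

Now $A=\mathcal T\otimes\Z$ has the required properties.
\QED

\section{Reduction to the Hyperfinite Factor}

\begin{Def}\label{Dtr}
{\rm Let $A$ be separable and nuclear. A class in $KK(A,\R)$ is {\it tracial} if
it has the form $\rho_*y$, where $N$ is a separable nuclear \CA,
$y\in KK(A,N)$ and $\rho:N\to M_n(\R)$ is a homomorphism. We say that $A$
satisfies the {\it tracial UCT} if every tracial class which vanishes on
$K_0(A)$ is zero.

This holds if $KK(A,\R)\to{\rm Hom}(K_0(A),\mathbb R)$ is injective. In
particular it follows from the UCT, since $K_0(\R)=\mathbb R$ is divisible and
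$K_1(\R)=0$.}
\end{Def}

To pass from $\R$ to $\ov B$ we must add up infinitely many null-homotopies.
They have to be equicontinuous and small in trace. Both properties will come
from generic continuity, a standard device in descriptive set theory. For a
space $\Omega$, let $C_\sigma(\Omega,\R)$ be the \CA\ of bounded
$\|\cdot\|_2$-continuous functions $\Omega\to\R$.

\begin{Lem}\label{LBaire}
Let $A$ and $D$ be separable, let $y\in KK(A,D)$ and let $\Omega$ be a Polish
space. Let $\pi:D\to C_\sigma(\Omega,\R)$ be a homomorphism with
$(\ev_\omega\pi)_*y=0$ for all $\omega\in\Omega$. Then there are a dense
$G_\delta$ set $G\subset\Omega$ and a separable $C^*$-subalgebra
$E\subset C_\sigma(G,\R)$ containing $\pi(D)|_G$ such that, for every compact
$L\subset G$, the image of $y$ in $KK(A,E|_L)$ is zero.
\end{Lem}

\Proof
Represent $y$ by $f:qA\to D\otimes\K$. For each $\omega$ there is a homotopy
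$h_t:qA\to\R\otimes\K$ from $(\ev_\omega\pi\otimes\id)f$ to $0$. Let $\{a_i\}$ be
a countable dense $\mathbb Q[\sqrt{-1}]$-$*$-subalgebra of $qA$. We record $h$
by two countable families of data. The first consists of the matrix entries of
$h_t(a_i)$ for rational $t$; they lie in balls of $\R$, which are Polish for
$\|\cdot\|_2$. The second consists of positive integers $m=m(i,l)$ such that
$$\|h_t(a_i)-1_mh_t(a_i)1_m\|\le1/l\quad\mbox{and}\quad
\|h_t(a_i)-h_{t'}(a_i)\|\le1/l\quad\mbox{whenever }|t-t'|\le1/m,$$
where $1_m$ is the unit of $M_m(\R)$. The records lie in a Polish product space.
The set of pairs consisting of a point $\omega$ and the record of a
null-homotopy at $\omega$ is Borel. Indeed, it is defined by countably many norm
inequalities for finite matrices and countably many identities between entries
and limits of finite sums of products of entries.

By the Jankov--von Neumann theorem there is a Baire measurable choice of a
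record for each $\omega$, and this choice is continuous on a dense $G_\delta$
set $G$ (18.1, 21.6 and 8.38 in \cite{Ke}). Let $E$ be generated by $\pi(D)|_G$
and the recorded entries, viewed as functions on $G$. On a compact set
$L\subset G$, each $m(i,l)$ is bounded. So the entries define a homomorphism
$qA\to C([0,1],E|_L\otimes\K)$, which is the required null-homotopy.
\QED

\begin{thm}\label{Tred}
Let $A$ satisfy the tracial UCT, let $D$ be separable and nuclear, and let
$x\in KK(A,D)$. Let $B\in\C$ and let $\gamma:T(B)\to T(D^+)$ be faithful. If
$\gamma(\tau)(x(g))=0$ for all $\tau\in T(B)$ and $g\in K_0(A)$, then
$[\gamma]\circ x=0$ in $KK(A,\ov B)$.
\end{thm}

\Proof
Step (I): (Approximate $\theta_\gamma$)

Choose a unital simple AF algebra $U$ with $T(U)=T(B)$ (\cite{Bl1}). Write
$U=\ov{\bigcup U_l}$ with increasing finite dimensional unital subalgebras.
There are affine maps $s_l:T(U_l)\to T(U)$ with $s_l(\tau|_{U_l})\to\tau$
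weak$^*$, uniformly in $\tau$. Indeed, extend the extremal traces of $U_l$ to
states of $U$. As $l\to\infty$ these accumulate only in $T(U)$, so we may send
each to a nearest point of $T(U)$, for a convex metric on the state space.

Consider the countably many traces $\gamma(s_l(t))$, with $t$ extremal in
$T(U_l)$. By \ref{Trange}, each is induced by a unital embedding of $D^+$ in a
member of $\C$ with a unique tracial state. Let $F$ be the tensor product of all
these algebras and the universal UHF algebra $Q$. Then $F\in\C$ and $\ov F=\R$.
By \ref{Tknown}(2), the identification $T(B)=T(U\otimes F)$ is induced by a
homomorphism $U\otimes F\to\ov B$. It extends to the completion and carries
$[\gamma]$ to $[\gamma]$. So we may assume that $B=U\otimes F$.

The embeddings give homomorphisms $\theta_l:D\to U_l\otimes F$ which induce
$\gamma\circ s_l$. By \ref{Tknown}(3) and \ref{Lexp}, after conjugating them by
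unitaries in $\bigcup_mU_m\otimes F$, we may assume that
$\theta_l\to\theta:=\theta_\gamma$ pointwise in $\|\cdot\|_2$.

Identify each $U_m\otimes F$ with a finite direct sum of copies of $F$. For
$b\in U_l\otimes F$, the largest $2$-norm of a coordinate of $b$ in
$U_m\otimes F$ tends to $\|b\|_2$ as $m\to\infty$. The coordinates of the maps
$\theta_l$ in $U_m\otimes F$, for all sufficiently large $m$, form a countable
set $\mathcal H$ of homomorphisms $D\to F$. Each of them induces a trace in
$\gamma(T(B))$.

Step (II): (A family of sums)

Let $(d_i)$ be dense in $D$. Let $Z_n$ be the set of pairs
$z=(\alpha_z,\beta_z)\in\mathcal H^2$ with
$\|\alpha_z(d_i)-\beta_z(d_i)\|_2<4^{-n}$ for $i\le n$. Let $\Lambda$ be the
disjoint union of the $Z_n$. Let $I\subset\ell^\infty(\Lambda,F)$ be the closure
of the ideal of families with $\sup_{z\in Z_n}\|b_z\|_2=O(4^{-n})$. We obtain
$$y=[(\alpha_z)_z,(\beta_z)_z]\in KK(D,I).$$
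Choose orthogonal projections $p_n\in Q$ of trace $2^{-n}$. Let
$p\in\ell^\infty(\Lambda,F)$ equal $p_n$ on $Z_n$.

The corner $pIp$ is full in $I$. Indeed, let $b\ge0$ have the above decay and
let $\ep>0$. For large $n$ and $z\in Z_n$ we have
$d_{\tr}((b_z-\ep)_+)<2^{-n}$, so $(b_z-2\ep)_+=v_z^*p_nv_z$ with $v_z=p_nv_z$.
For the finitely many other $n$, use that $p_n$ is full in $F$. Hence $y$ comes
from a class $y'\in KK(D,D')$ for a separable subalgebra $D'\subset pIp$.

Add a point $0_n$ to $Z_n$, and put $b_{0_n}=0$ for all $b$. Let
$\Omega=\prod_n(Z_n\cup\{0_n\})$, a product of countable discrete spaces. Define
a homomorphism
$$\pi:D'\to C_\sigma(\Omega,\R),\qquad\pi(b)(\omega)=\sum_nb_{\omega(n)}.$$

Step (III): (Each sum vanishes)

Fix $\omega\in\Omega$. We claim that $(\ev_\omega\pi)_*(y'\circ x)=0$. The map
$\ev_\omega\pi$ factors through $\prod_np_nFp_n$. On $K_0$ of this product, the
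trace of $\R$ is the sum of the traces of the coordinates. For $g\in K_0(A)$,
the coordinate of $y'(x(g))$ at $z$ has trace
$\tr((\alpha_z)_*x(g))-\tr((\beta_z)_*x(g))=0$. So our class vanishes on
$K_0(A)$, and it remains to show that it is tracial.

Identify $p_nFp_n$ with $F$. Let $y_\omega\in KK(D,\ell^\infty(F))$ be the image
of $y'$. Since $2^{n/2}4^{-n}\to0$, the algebra $D'$ is mapped to
$\|\cdot\|_2$-null sequences. So the image of $y_\omega$ in $KK(D,F_\infty)$
comes from $KK(D,J_F)$. Take $\mu\in\mathcal H$, viewed as a map into
$F_\infty$. It is a lift of an admissible map. By \ref{Llift}(2), the image of
$y_\omega$ equals $[\mu']-[\mu]$ for a homomorphism $\mu':D\to F_\infty$.

Thus this image comes from a class $y_0\in KK(D,N_0)$, where
$N_0=\mu'(D)\oplus\mu(D)\subset M_2(F_\infty)$. The preimage $N$ of $N_0$ in
$M_2(\ell^\infty(F))$ is separable and nuclear. The boundary of $y_0$ in
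$KK^1(D,c_0(M_2(F)))$ is zero by naturality, so $y_0$ lifts to $KK(D,N)$. The
lift differs from $y_\omega$ by a class which comes from $c_0(M_2(F))\subset N$.
Hence $y_\omega$ comes from $KK(D,N)$. This proves the claim.

Step (IV): (Add up the null-homotopies)

Apply \ref{LBaire} to $y'\circ x$ and $\pi$, obtaining $G$ and $E$. The
homeomorphisms of $\Omega$ which exchange two values in one coordinate are
countable in number. So there is $\omega\in G$ with the following property: for
all $n$ and $z\in Z_n\cup\{0_n\}$, the point $\omega^z$ obtained by changing
$\omega(n)$ to $z$ lies in $G$. Let $(e_i)$ be dense in $E$. By continuity at
$\omega$, there are $n_1<n_2<\cdots$ with
\begin{equation}\label{close}
\|e_i(\omega^z)-e_i(\omega)\|_2<2^{-l}\qquad
(i\le l,\ z\in Z_{n_l}\cup\{0_{n_l}\}).
\end{equation}
Pass to a subsequence of $(\theta_l)$ with
$\|\theta_l(d_i)-\theta(d_i)\|_2<4^{-n_l}/2$ for $i\le n_l$. For each $l$ choose
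$U_m\otimes F\cong F^{k_l}$ so large that the coordinates
$z(l,1),\dots,z(l,k_l)$ of the pair $(\theta_{l+1},\theta_l)$ lie in $Z_{n_l}$.
The inclusion of this subalgebra extends to a $\|\cdot\|_2$-contractive
homomorphism $\lambda_l:\R^{k_l}\to\ov B$. Define
$$\eta:\ell^\infty(\Lambda,F)\to\ell^\infty(\ov B),\qquad
\eta(b)_l=\lambda_l\big((b_{z(l,i)})_i\big).$$
Then $\eta(I)\subset\Sm$ and $\eta_*y=[(\theta_{l+1})_l,(\theta_l)_l]$.

The points $\omega^{z(l,i)}$ and $\omega^{0_{n_l}}$ form a sequence converging
to $\omega$. Together with $\omega$ they form a compact set $L\subset G$. Define
$\rho,\rho':E|_L\to\ell^\infty(\ov B)$ by
$$\rho(e)_l=\lambda_l\big((e(\omega^{z(l,i)}))_i\big),\qquad
\rho'(e)_l=\lambda_l\big((e(\omega^{0_{n_l}}))_i\big).$$
By (\ref{close}), they agree modulo $\Sm$. On $D'$, the map $\rho\pi$ is the
orthogonal sum of $\rho'\pi$ and $\eta$. Since $y'\circ x$ vanishes in
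$KK(A,E|_L)$, we obtain
$$[(\theta_{l+1})_l,(\theta_l)_l]\circ x=\eta_*(y'\circ x)
=[\rho,\rho']\circ\pi_*(y'\circ x)=0\quad\mbox{in }KK(A,\Sm).$$
By (\ref{tele}), $[\theta]\circ x=[\theta_1]\circ x$. Finally, $\theta_1$
factors through $\lambda_1$. Each of its coordinates sends $x$ to a tracial
class which vanishes on $K_0(A)$, hence to zero. So $[\theta_1]\circ x=0$.
\QED

\section{The Main Theorem}

The following lemma extends Theorem A of \cite{Sc2} to non-unital algebras and
maps. The proof is an adaptation of Schafhauser's.

\begin{Lem}\label{Lrigid}
Let $A,B\in\C$ and let $\phi:A\to B$ be a homomorphism which is a
$KK$-equivalence. Suppose that $\tau\circ\phi=c\,\gamma(\tau)$ for all
$\tau\in T(B)$, where $0<c\le1$ and $\gamma:T(B)\to T(A)$ is an affine
homeomorphism. Then $\phi\otimes\id_\K$ is approximately unitarily equivalent to
an isomorphism.
\end{Lem}

\Proof
Choose $m>1/c$. Put $A'=M_m(A)$, identify $T(A')$ with $T(A)$, and let
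$e:A\to A'$ be the corner embedding. Choose $\theta_0:B\to\ov{A'}$ with
$\sigma\circ\theta_0=(mc)^{-1}\gamma^{-1}(\sigma)$ for $\sigma\in T(A')$. Both
$\theta_0$ and $\iota e$ are admissible, since $A$ and $B$ are simple and
$m\ge mc>1$. The maps $\theta_0\phi$ and $\iota e$ agree on traces. So there is
a unitary $u\in(A')^\infty$ such that $\theta=\Ad u\circ\theta_0$ satisfies
$\theta\phi=qje$.

Then $[\theta]=q_*([je]\circ[\phi]^{-1})$, so $\theta$ has a lift $\psi_0$.
Choose a lift $\psi$ with $[\psi,\psi_0]=[je,\psi_0\phi]\circ[\phi]^{-1}$. Then
$[\psi\phi,je]=0$. Applying $r^*$ gives $[r^*\psi\phi,je]=0$ for each $r$.
Hence $[r^*\psi\phi,\psi\phi]=0$.

The unitary $w=u\,r^*(u)^*$ satisfies $\Ad w\circ r^*\theta=\theta$. It commutes
with $qje(A)$, because $r^*\theta\phi=\theta\phi=qje$. Write $w=e^{ih}e^{ik}$ in
the commutant of $qje(A)$, using \ref{Lexp}. Self-adjoint lifts of $h$ and $k$
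give a unitary lift $v$ of $w$. Then $\Ad v\circ r^*\psi$ is a lift of $\theta$,
and by \ref{NKK},
$$[\Ad v\circ r^*\psi,\psi]\circ[\phi]=[\Ad v\circ r^*\psi\phi,\psi\phi]
=[r^*\psi\phi,\psi\phi]=0.$$
As $[\phi]$ is invertible, \ref{Llift}(3) shows that $r^*\psi$ and $\psi$ are
unitarily equivalent. So $\psi$ is unitarily equivalent to $j\chi$ for some
$\chi:B\to A'$. By \ref{Llift}(3) again, $\psi\phi$ and $je$ are unitarily
equivalent. Thus $\chi\phi$ and $e$ are approximately unitarily equivalent.

By \ref{Lphantom}, $[\chi]$ is invertible. Also $\chi$ has the same traces as
$\theta_0$. So we may repeat the argument with $\chi$ in place of $\phi$. This
gives $\phi':A'\to M_l(B)$ with $\phi'\chi$ approximately unitarily equivalent to
the corner embedding of $B$. Now tensor with $\K$ and work modulo approximate
unitary equivalence. Corner embeddings become invertible. So $\chi\otimes\id$ has
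a left and a right inverse, and therefore $\phi\otimes\id$ is invertible.
Elliott's intertwining argument completes the proof.
\QED

\begin{thm}\label{Tmain}
Let $A,B\in\C$ be both unital or both non-unital. Then $A\cong B$ if and only if
there are a $KK$-equivalence $\kappa\in KK(A,B)$, with $\kappa([1_A])=[1_B]$ in
the unital case, and an affine homeomorphism $\gamma:T(B)\to T(A)$ such that
$$\iota_*\kappa=[\gamma]\quad\mbox{in }KK(A,\ov B).$$
If $A$ satisfies the tracial UCT, this equation may be replaced by
$$\tau(\kappa(g))=\gamma(\tau)(g)\qquad(\tau\in T(B),\ g\in K_0(A)).$$
With no assumption on units, such a pair $(\kappa,\gamma)$ gives an isomorphism
$A\otimes\K\to B\otimes\K$ which induces $\gamma$ and, up to a phantom,
$\kappa$.
\end{thm}

\Proof
An isomorphism gives such a pair by \ref{Dgamma}. Conversely, suppose that
(\ref{comp}) holds. The map $\theta_\gamma\oplus0:A\to M_2(\ov B)$ is
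admissible. By \ref{Texist} there is $\phi:A\to M_2(B)$ such that
$(\tau\otimes\Tr)\circ\phi=\gamma(\tau)$ and $[\phi]-\kappa$ is a phantom. By
\ref{Lphantom}, $[\phi]$ is invertible. Now \ref{Lrigid} gives an isomorphism
$\alpha:A\otimes\K\to B\otimes\K$ with the stated properties.

In the unital case, $\alpha(1_A\otimes e_{11})$ and $1_B\otimes e_{11}$ have the
same class in $K_0(B)$. They are equivalent by stable rank one, so $A\cong B$.

In the non-unital case, let $h_A$ and $h_B$ be strictly positive elements. Put
$a=\alpha(h_A\otimes e_{11})$ and $b=h_B\otimes e_{11}$. Then
$d_\tau(a)=d_\tau(b)=1$ for all $\tau$, and $0$ is an accumulation point of both
spectra. Since traces are faithful, $d_\tau((a-\ep)_+)<d_\tau(b)$ and
$d_\tau((b-\ep)_+)<d_\tau(a)$ for all $\ep>0$. So $a$ and $b$ are Cuntz
equivalent. By stable rank one they generate isomorphic hereditary subalgebras
(Theorem 3 in \cite{CEI}). Thus $A\cong B$.

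Finally, suppose that $A$ satisfies the tracial UCT and that (\ref{pair}) holds.
Apply \ref{Tred} to $D=A\oplus B$, to $x=(-[\id_A],\kappa)$, and to the faithful
map on traces induced by $\theta_\gamma\oplus\iota\oplus0:D\to M_3(\ov B)$. The
conclusion is $\iota_*\kappa-[\gamma]=0$.
\QED

Let $A$ and $B$ be infinite dimensional unital separable simple nuclear \CA s of
tracial topological rank zero. They are $\Z$-stable (\cite{MS}), so they belong
to $\C$. As they have real rank zero, their tracial states are the same as the
states on $K_0$. So an isomorphism of their scaled ordered $K_0$-groups
determines a unique $\gamma$ which satisfies (\ref{pair}). This gives:

\begin{Cor}\label{CTAF}
Two such algebras $A$ and $B$ are isomorphic if and only if there is a
$KK$-equivalence $\kappa$ which induces an isomorphism
$$(K_0(A),K_0(A)_+,[1_A])\cong(K_0(B),K_0(B)_+,[1_B])$$
and satisfies $\iota_*\kappa=[\gamma]$. The last condition is automatic if $A$
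satisfies the tracial UCT.
\end{Cor}

If $A$ and $B$ satisfy the UCT, every isomorphism of their $K$-groups comes from
a $KK$-equivalence (\cite{RS}), and we recover the theorem of \cite{Ln}. The next
corollary applies to algebras for which the UCT is not known.

\begin{Cor}\label{Cssa}
Let $\mathcal D$ be a finite strongly self-absorbing \CA\ and let $C$ be a
separable nuclear \CA\ which satisfies the UCT. If $A\in\C$ is $KK$-equivalent
to $C\otimes\mathcal D$, then $A$ satisfies the tracial UCT. Hence
{\rm (\ref{pair})} suffices in {\rm \ref{Tmain}} for $A$ and every $B\in\C$.
\end{Cor}

\Proof
It is enough to show that the restriction
$KK^*(C\otimes\mathcal D,\R)\to KK^*(C,\R)$ is bijective. The class of $C$ for
which this holds is closed under $KK$-equivalence, suspensions, countable direct
sums and mapping cones. So we may take $C=\mathbb C$. Surjectivity is clear,
because $\mathcal D$ embeds unitally in every non-zero corner of $\R$.

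Suppose that $x\in KK^*(\mathcal D,\R)$ restricts to zero on $\mathbb C$.
Consider $x\otimes[\tr]\in KK^*(\mathcal D\otimes\mathcal D,\R\bar\otimes\R)$. Its
restriction to the second factor is zero. Its restriction to the first factor is
$i_*x$, where $i(a)=a\otimes1$. The two factor embeddings have the same
$KK$-class (\cite{DW}, \cite{W}), so $i_*x=0$. After identifying
$\R\bar\otimes\R$ with $\R$, the map $i$ is approximately inner for
$\|\cdot\|_2$. By \ref{Tclass}, applied to separable subalgebras of $\R$, we get
$x=0$.
\QED

We end by showing that the tracial UCT is exactly what Schafhauser's conjecture
requires.

\begin{thm}\label{Tequiv}
The following are equivalent.

{\rm (1)} Unital algebras $A,B\in\C$ are isomorphic whenever there are a unit
preserving $KK$-equivalence $\kappa$ and an affine homeomorphism $\gamma$ which
satisfy {\rm (\ref{pair})}.

{\rm (2)} Statement {\rm (1)} holds when $A$ and $B$ have exactly two extremal
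tracial states.

{\rm (3)} If two faithful tracial states $\tau_1,\tau_2$ on a unital separable
nuclear \CA\ $C$ agree on $K_0(C)$, then $[\tau_1]=[\tau_2]$ in $KK(C,\R)$.

{\rm (4)} Every $A\in\C$ satisfies the tracial UCT.
\end{thm}

\Proof
(4) implies (1) by \ref{Tmain}, and (1) contains (2).

(2) $\Rightarrow$ (3). Apply \ref{Trange} to $(\tau_1,\tau_2)$ and to
$(\tau_1,\tau_1)$, obtaining $A$ and $B$. The embeddings of $C$ give a unit
preserving $KK$-equivalence from $A$ to $B$. It satisfies (\ref{pair}) for
either identification of the trace simplices. So $A\cong B$. The two extremal
traces of $B$ have the same class in $KK(B,\R)$, since this is so after
restriction to $C$. Hence the same is true for $A$. Restricting to $C$ gives
$[\tau_1]=[\tau_2]$.

(3) $\Rightarrow$ (4). Let $x=\rho_*y$ be a tracial class which vanishes on
$K_0(A)$, where $y\in KK(A,N)$ and $\rho:N\to M_n(\R)$. We may assume that $\rho$
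is injective, so that $N$ has a faithful bounded trace. By Bott periodicity and
the Connes--Higson construction (Section 25 of \cite{Bl2}), $y$ is represented by
an asymptotic morphism $\phi_t:S^2A\to N\otimes\K$, $t\ge0$. Choose a continuous
path of finite rank positive contractions $h_t\in\K$ with $h_0=e_{11}$ and
$\|h_t\phi_t(a)h_t-\phi_t(a)\|\to0$ for all $a$.

Let $C$ be the \CA\ of pairs $(a,f)$, where $a\in S^2A$ and $f$ is a bounded
continuous function on $[0,\infty)$ with
$$f(t)\in N\otimes h_t\K h_t\quad\mbox{and}\quad\|f(t)-\phi_t(a)\|\to0.$$
The map $C\to S^2A$ is onto. Its kernel is a full hereditary subalgebra of the
contractible algebra $C_0([0,\infty),N\otimes\K)$. So $C$ is separable and
nuclear, and $C\to S^2A$ is a $KK$-equivalence. The asymptotic morphism
$(\ev_t)$ on $C$ is homotopic to $\ev_0:C\to N$. Hence $x$ corresponds to the
class of the homomorphism $\psi=\rho\circ\ev_0:C\to M_n(\R)$. Using the quotient
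$S^2A$ and the evaluations at rational $t$, we find a faithful tracial state
$\sigma$ on $C^+$.

Let $\sigma_1=\tr\circ\psi^+$, and let $\sigma_2$ be the character of $C^+$ which
vanishes on $C$. They agree on $K_0(C^+)$, because $\psi$ vanishes on $K_0(C)$.
By (3), $[(\sigma_1+\sigma)/2]=[(\sigma_2+\sigma)/2]$. By \ref{Dgamma}, applied
in $M_2(\R)$, we have $2[(\sigma_i+\sigma)/2]=[\sigma_i]+[\sigma]$. So
$[\sigma_1]=[\sigma_2]$, and this class restricts to zero on $C$. By
\ref{Dgamma}, applied in $M_n(\R)$, the class $[\psi]$ is the restriction of
$n[\sigma_1]$. Thus $x=0$.
\QED

{\small
\begin{thebibliography}{CETWW}

\bibitem[AAS]{AAS} P. Antonini, S. Azzali and G. Skandalis, {\em Bivariant
$K$-theory with $\mathbb R/\mathbb Z$-coefficients and rho classes of unitary
representations}, J. Funct. Anal. {\bf 270} (2016).

\bibitem[Bl1]{Bl1} B. Blackadar, {\em Traces on simple AF \CA s}, J. Funct.
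Anal. {\bf 38} (1980).

\bibitem[Bl2]{Bl2} B. Blackadar, {\em $K$-Theory for Operator Algebras}, 2nd
ed., Cambridge Univ. Press, 1998.

\bibitem[BG]{BG} B. Bouwen and J. Gabe, {\em A unified approach for classifying
simple nuclear \CA s}, preprint.

\bibitem[BO]{BO} N. P. Brown and N. Ozawa, {\em \CA s and Finite-Dimensional
Approximations}, Amer. Math. Soc., 2008.

\bibitem[C+]{TC} J. Carri\'on, J. Castillejos, S. Evington, J. Gabe,
C. Schafhauser, A. Tikuisis and S. White, {\em Tracially complete \CA s},
arXiv:2310.20594.

\bibitem[CGSTW]{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and
S. White, {\em Classifying $*$-homomorphisms I: Unital simple nuclear \CA s},
arXiv:2307.06480.

\bibitem[CE]{CE} J. Castillejos and S. Evington, {\em Nuclear dimension of
simple stably projectionless \CA s}, Anal. PDE {\bf 13} (2020).

\bibitem[CETW]{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White,
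{\em Classifying maps into uniform tracial sequence algebras}, M\"unster J.
Math. {\bf 14} (2021).

\bibitem[CETWW]{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and
W. Winter, {\em Nuclear dimension of simple \CA s}, Invent. Math. {\bf 224}
(2021).

\bibitem[CEI]{CEI} K. Coward, G. A. Elliott and C. Ivanescu, {\em The Cuntz
semigroup as an invariant for \CA s}, J. Reine Angew. Math. {\bf 623} (2008).

\bibitem[Cu]{Cu} J. Cuntz, {\em A new look at $KK$-theory}, $K$-Theory {\bf 1}
(1987).

\bibitem[DW]{DW} M. Dadarlat and W. Winter, {\em On the $KK$-theory of strongly
self-absorbing \CA s}, Math. Scand. {\bf 104} (2009).

\bibitem[EGLN]{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, {\em On the
classification of simple amenable \CA s with finite decomposition rank, II},
J. Noncommut. Geom. {\bf 19} (2025).

\bibitem[EK]{EK} G. A. Elliott and D. Kucerovsky, {\em An abstract
Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math.
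{\bf 198} (2001).

\bibitem[ET]{ET} S. Evington and A. Tikuisis, {\em The real and stable rank of
tracially complete \CA s}, arXiv:2604.24206.

\bibitem[FLL]{FLL} X. Fu, K. Li and H. Lin, {\em Tracial approximate
divisibility and stable rank one}, J. London Math. Soc. {\bf 106} (2022).

\bibitem[Ga1]{Ga1} J. Gabe, {\em A note on nonunital absorbing extensions},
Pacific J. Math. {\bf 284} (2016).

\bibitem[Ga2]{Ga2} J. Gabe, {\em A new proof of Kirchberg's
$\mathcal O_2$-stable classification}, J. Reine Angew. Math. {\bf 761} (2020).

\bibitem[GL]{GL} G. Gong and H. Lin, {\em On classification of nonunital
amenable simple \CA s, IV: Stably projectionless \CA s}, Ann. K-Theory {\bf 9}
(2024).

\bibitem[GLN]{GLN} G. Gong, H. Lin and Z. Niu, {\em A classification of finite
simple amenable $\Z$-stable \CA s, I and II}, C. R. Math. Acad. Sci. Soc. R.
Can. {\bf 42} (2020).

\bibitem[HR]{HR} J. Hjelmborg and M. R\o rdam, {\em On stability of \CA s},
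J. Funct. Anal. {\bf 155} (1998).

\bibitem[HW]{HW} S. Hua and S. White, {\em Uniqueness for embeddings of nuclear
\CA s into type II$_1$ factors}, arXiv:2601.08779.

\bibitem[JS]{JS} X. Jiang and H. Su, {\em On a simple unital projectionless
\CA}, Amer. J. Math. {\bf 121} (1999).

\bibitem[Ke]{Ke} A. S. Kechris, {\em Classical Descriptive Set Theory},
Springer, 1995.

\bibitem[K]{K} E. Kirchberg, {\em Exact \CA s, tensor products, and the
classification of purely infinite algebras}, Proc. ICM (Z\"urich, 1994),
Birkh\"auser, 1995.

\bibitem[Ku]{Ku} A. Kumjian, {\em On certain Cuntz--Pimsner algebras}, Pacific
J. Math. {\bf 217} (2004).

\bibitem[LN]{LN} M. Laca and S. Neshveyev, {\em KMS states of quasi-free
dynamics on Pimsner algebras}, J. Funct. Anal. {\bf 211} (2004).

\bibitem[Ln]{Ln} H. Lin, {\em Classification of simple \CA s of tracial
topological rank zero}, Duke Math. J. {\bf 125} (2004).

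\bibitem[MS]{MS} H. Matui and Y. Sato, {\em Strict comparison and
$\Z$-absorption of nuclear \CA s}, Acta Math. {\bf 209} (2012).

\bibitem[P]{P} N. C. Phillips, {\em A classification theorem for nuclear purely
infinite simple \CA s}, Doc. Math. {\bf 5} (2000).

\bibitem[Pi]{Pi} M. Pimsner, {\em A class of \CA s generalizing both
Cuntz--Krieger algebras and crossed products by $\mathbb Z$}, Fields Inst.
Commun. {\bf 12} (1997).

\bibitem[Ro]{Ro} M. R\o rdam, {\em The stable and the real rank of
$\Z$-absorbing \CA s}, Internat. J. Math. {\bf 15} (2004).

\bibitem[RS]{RS} J. Rosenberg and C. Schochet, {\em The K\"unneth theorem and
the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke
Math. J. {\bf 55} (1987).

\bibitem[Sc1]{Sc1} C. Schafhauser, {\em Subalgebras of simple AF-algebras}, Ann.
of Math. {\bf 192} (2020).

\bibitem[Sc2]{Sc2} C. Schafhauser, {\em $KK$-rigidity of simple nuclear \CA s},
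arXiv:2408.02745.

\bibitem[STW]{STW} C. Schafhauser, A. Tikuisis and S. White, {\em Nuclear \CA s:
99 problems}, arXiv:2506.10902.

\bibitem[Sw]{Sw} J. Schweizer, {\em Dilations of $C^*$-correspondences and the
simplicity of Cuntz--Pimsner algebras}, J. Funct. Anal. {\bf 180} (2001).

\bibitem[Sk]{Sk} G. Skandalis, {\em Une notion de nucl\'earit\'e en
$K$-th\'eorie (d'apr\`es J. Cuntz)}, $K$-Theory {\bf 1} (1988).

\bibitem[Sz]{Sz} G. Szab\'o, {\em The uniqueness theorem for Kasparov theory},
arXiv:2601.23029.

\bibitem[Th]{Th} K. Thomsen, {\em On absorbing extensions}, Proc. Amer. Math.
Soc. {\bf 129} (2001).

\bibitem[TWW]{TWW} A. Tikuisis, S. White and W. Winter, {\em Quasidiagonality of
nuclear \CA s}, Ann. of Math. {\bf 185} (2017).

\bibitem[W]{W} W. Winter, {\em Strongly self-absorbing \CA s are $\Z$-stable},
J. Noncommut. Geom. {\bf 5} (2011).

\bibitem[X]{X} {\em A classification theorem for amenable, strongly outer
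actions}, preprint, December 2026, arXiv:2612.11494.

\end{thebibliography}
}
\end{document}
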